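# Virasoro uniformization and the stable coherent cohomology of the moduli space of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** A representation of the group of formal coordinate changes at the marked points determines a vector bundle on the moduli stack $\mathcal M_{g,m}$ and on its Deligne–Mumford compactification. We prove that, in each fixed degree and for large genus, the coherent cohomology of this bundle on either stack is the cohomology of the group. It is therefore given by the Gelfand–Fuks cohomology of formal vector fields. For example, for $k\ge2$ and large $g$, the bundle of $k$-differentials on $\mathcal M_g$ has cohomology in degree $q$ precisely when $k=(3q^2\pm q)/2$.

We deduce that the torsors of projective structures and of bidifferentials are the only nontrivial torsors under their translation bundles, and that the Hodge cohomology of the open stack $\mathcal M_g$ is stably the polynomial algebra on the kappa classes. The proof rests on a Lefschetz theorem obtained from the critical values of rational functions.

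## 1. Introduction

This article is about the extent to which the algebraic geometry of the moduli space of curves is dictated by the formal disc. We work over $\mathbb C$, and cohomology is that of algebraic stacks.

Our starting point is a paper of Looijenga [L3], which studies two affine spaces attached to a curve $C$. One consists of the projective structures on $C$; its local version is dual to the Virasoro extension. The other consists of the symmetric bidifferentials with biresidue one, and is identified there with the space of Lagrangian supplements of $H^0(C,\Omega_C)$ in $H^1_{dR}(C)$. Let $\pi$ be the universal curve over $\mathcal M_g$, $\omega$ its relative dualizing sheaf and $\mathbb E=\pi_*\omega$. When $C$ moves, the two affine spaces define extensions
$$0\to\pi_*\omega^{2}\to\mathcal P\to\mathcal O\to0,\qquad 0\to\operatorname{Sym}^2\mathbb E\to\mathcal B\to\mathcal O\to0.\tag{1.1}$$
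Both are of local origin. Are there others? And is the same true of higher extensions?

Let $\mathbb G=\operatorname{Aut}\mathbb C[[t]]$, and let $\mathbb C_n$ be the $n$-th power of its character on the cotangent line. The formal coordinates at the marked points form a $\mathbb G^m$-torsor over $\overline{\mathcal M}_{g,m}$. So a representation $V$ of $\mathbb G^m$ defines a vector bundle $\mathcal V$. The characters give the line bundles $\psi^n=\bigotimes_i\psi_i^{n_i}$, $n\in\mathbb Z^m$, where $\psi_i$ is the $i$-th cotangent line.

**Theorem 1.1.** *Let $V$ be a finite dimensional algebraic representation of $\mathbb G^m$ and let $q\ge0$. For all sufficiently large $g$, the natural maps*
$$H^q(\mathbb G^m,V)\to H^q(\overline{\mathcal M}_{g,m},\mathcal V)\to H^q(\mathcal M_{g,m},\mathcal V)$$
*are isomorphisms.*

The group $H^q(\mathbb G,\mathbb C_n)$ is the weight $n$ part of the cohomology of the Lie algebra $t^2\mathbb C[[t]]\frac d{dt}$. By Goncharova's theorem [Go], it has dimension one if $n=(3q^2\pm q)/2$ and is zero otherwise. So for large $g$ the dimension of $H^q(\mathcal M_{g,m},\psi^n)$ is the coefficient of $z^qx^n$ in
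$$\prod_{i=1}^m\Big(1+\sum_{j\ge1}z^j\big(x_i^{(3j^2-j)/2}+x_i^{(3j^2+j)/2}\big)\Big).$$
The bound on $g$ must depend on $n$, because $\psi_i$ is big.

**Corollary 1.2.** *Each of the following holds for $g$ large in terms of the indices involved.*

1. *For $k\ge2$, the group $H^q(\mathcal M_g,\pi_*\omega^k)$ has dimension one if $k=(3q^2\pm q)/2$ and is zero otherwise. Also $H^q(\mathcal M_g,\mathbb E)=0$.*
2. *The group $H^q(\mathcal M_g,\operatorname{Sym}^2\mathbb E)$ is zero for $q\neq1$. The classes of the extensions (1.1) are nonzero and span their extension groups.*
3. *A nonempty tensor product of bundles $\pi_*\omega^{k}$, $k\ge1$, has no nonzero sections on $\mathcal M_g$. In particular this holds for $(\Omega^1_{\mathcal M_g})^{\otimes p}$, $p\ge1$.*
4. *The group $H^q(\mathcal M_g,\Omega^p)$ is zero for $p\ne q$. For $p=q$ it is the degree $p$ part of $\mathbb C[\kappa_1,\kappa_2,\dots]$, where $\deg\kappa_i=i$.*

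The moduli space of curves with formal coordinates is infinitesimally homogeneous under the Virasoro algebra [ADKP, BS, Ko]. In [ADKP] this is used to identify the Virasoro class with a generator of $H^2(\mathcal M_g)$. The work closest to ours is that of Kawazumi [Ka]. He computed Gelfand–Fuks cohomology groups of punctured curves, mapped them to the $(p,p)$ cohomology of moduli space, and showed that they stably give the algebra of kappa classes. These results construct classes; they do not bound the sheaf cohomology of moduli space.

Vanishing theorems are known for particular bundles. Hacking [Hk] proved that $\overline{\mathcal M}_{g,m}$ is rigid. Favale, Pirola and Torelli [FPT], motivated by the projective structure of [BCFP], proved that $H^0(\mathcal M_g,\Omega^1)=0$ for $g\ge5$. We know of no earlier stability theorem for coherent cohomology with positive coefficients. The topological stability theorems of Harer [Ha], Madsen–Weiss [MW] and Looijenga [L2] enter our proof of Theorem 1.1 only through the case of trivial coefficients on $\overline{\mathcal M}_{g,m}$. Our bound on $g$ is poor and we do not make it explicit.

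Section 2 collects some facts on positivity. Section 3 contains the main geometric step: a class in $H^q(\overline{\mathcal M}_{g,m},\psi^n)$ is controlled by its restriction to a thickening of the strata on which almost all of the genus has split off. The thickening is thin enough for an induction on $\sum\sqrt{n_i}$. The use of critical values for this purpose is inspired by Looijenga's vanishing theorem for the tautological ring [L1]. In Section 4 we treat negative exponents and remove the boundary. In Section 5 we prove stability and compute the limit by means of plane curves. The last section derives the corollary.

## 2. Basic bundles and their positivity

We write $\delta$ for the boundary divisor and $\omega_{\log}$ for $\omega$ twisted by the marked points. The bundles $\psi_i$ and $\omega_{\log}$ are nef, and $\kappa_1=\pi_*(\omega_{\log}^2)$ is ample [ACG, Ch. XIV]. We repeatedly use that a proper surjection onto a smooth stack is split injective on the cohomology of vector bundles. (Cut it down to a generically finite map, resolve, and take the trace.)

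### 2.1. Basic bundles

For $k\ge0$ put $\mathcal N_k=R^1\pi_*\omega_{\log}^{-k}$. A *basic bundle* on $\overline{\mathcal M}_{g,m}$ is one of the form
$$F=\psi^n\otimes B,\qquad B=\mathcal N_{k_1}\otimes\dots\otimes\mathcal N_{k_s},\quad s\ge0.$$
Its *size* is
$$\|n\|=\sum_i\sqrt{n_i^+},\qquad n_i^+=\max(n_i,0).$$
Only finitely many sizes lie below a given bound, so we may use induction on the size. We call $F$ *mixed* if some $n_i$ is negative.

For basic bundles, "for large $g$" will mean that the bound depends only on the cohomological degree, $m$, $s$ and $n^+$. It does not depend on the negative exponents or on the $k_j$. We say that an object is *built from* certain others if it is obtained from them by extensions, increasing unions and direct summands.

Let $\Gamma$ be a stable graph. By the normalization sequence, the pull-back of $\mathcal N_k$ to $\prod_w\overline{\mathcal M}_{g(w),m(w)}$ is an extension of the sum of the bundles $\mathcal N_k$ of the vertices by a trivial bundle. So the pull-back of a basic bundle is built from exterior products of basic bundles. These have the same exponents at the marked points and at most $s$ factors $\mathcal N_k$. The conormal line of an edge is the product of the cotangent lines at its two branches.

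### 2.2. Two lemmas

**Lemma 2.1.** *Let $Y$ be a smooth projective variety with a morphism to $\overline{\mathcal M}_{g,m}$ such that the preimage of $\delta$ is supported on a simple normal crossing divisor. If $\mathcal L$ is nef and big on $Y$, then $H^j(Y,\mathcal L^{-1}\otimes B)=0$ for $j<\dim Y-s$.*

*Proof.* The $s$-fold fibre power of the curve over $Y$ has toric, hence rational, singularities. Our group is a summand of $H^{j+s}$ of the inverse of $\mathcal L\otimes(\omega_{\log}^{k_1}\boxtimes\dots\boxtimes\omega_{\log}^{k_s})$ on this fibre power. That line bundle is nef of numerical dimension at least $\dim Y$. By the Kawamata–Viehweg theorem, the inverse of a nef line bundle has no cohomology below its numerical dimension [Kw]. ∎

**Lemma 2.2.** *Let $g\ge2$ and $m\ge1$. There are a modification of $\overline{\mathcal M}_{g,m}$ which is an isomorphism over $\mathcal M_{g,m}$, a $\mathbb Q$-divisor $E$ on it supported over $\delta$, and $\varepsilon>0$, such that $E\ge\varepsilon\delta$ and $\psi_1-E$ is nef and big.*

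*Proof.* Let $\pi$ forget the first point. For large $k$ the determinant $\lambda_k$ of $\pi_*\omega_{\log}^k$ is ample, since its class is $\frac12k^2\kappa_1+O(k)$. Taking jets of high order at the first point maps $\pi^*\pi_*\omega_{\log}^k$ to a bundle filtered by powers of $\psi_1$. This map is injective on every fibre over $\mathcal M_{g,m}$.

Take the top exterior power and saturate it on a blow-up. We find an effective divisor $E'$ over $\delta$ such that $\pi^*\lambda_k(E')$ is a subbundle of a bundle filtered by powers of $\psi_1$. Quotients and extensions of nef bundles are nef, so $N\psi_1-\pi^*\lambda_k-E'$ is nef for large $N$.

As $\psi_1$ is nef and $\pi$-ample, $\psi_1+\pi^*\lambda_k-\varepsilon'\delta$ is ample for small $\varepsilon'>0$. Add the two classes and divide by $N+1$. ∎

## 3. A Lefschetz theorem

In this section $X=\overline{\mathcal M}_{g,m+1}$, with marked points $p_1,\dots,p_m,a$, and $X^\circ=\mathcal M_{g,m+1}$. We fix a basic bundle $F=\psi^n\otimes B$ of positive size whose exponent at $a$ is $\le0$. We put $\nu_i=n_i^+$ and fix integers $q\ge 0$ and $r$ with
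$$\max(4\|n\|^2,\;q+s+2)\le r\le g/2-1 .$$

### 3.1. Cuts

Let $x$ be a geometric point of $X$ with dual graph $\Gamma_x$. For a vertex $w$ put $\chi(w)=2g(w)-2+\operatorname{val}(w)\ge1$, legs included. For an edge $e$ let $t_e$ be the equation of the corresponding branch of $\delta$ in the strictly henselian local ring $\mathcal O_x$.

A *cut* is a set $T$ of vertices with the following properties:

- $T$ spans a connected subgraph and carries $a$;
- every connected component of the complement of $T$ carries some $p_i$;
- $\tau(T):=\sum_{p_i\text{ not on }T}\sqrt{\nu_i}$ is positive;
- $\sum_{w\notin T}\chi(w)<r$.

Let $\partial T$ be the set of edges leaving $T$. Since $\operatorname{val}(w)\le3\chi(w)$, we have $|\partial T|\le3r$, and the subcurve $T$ has arithmetic genus at least $g-2r$. Define
$$I_T=\Big(\prod_{e\in\partial T}t_e^{j_e}\ :\ \sum_{e\in\partial T}\sqrt{j_e}\ge\tau(T)\Big)\subset\mathcal O_x .$$
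The module $\mathcal O_x/I_T$ is supported where all nodes of $\partial T$ persist, and the cut persists there too. So there are coherent sheaves $Q^i$ on $X$ with stalks
$$Q^i_x=\bigoplus_{T_0\subsetneq\dots\subsetneq T_i}\mathcal O_x/(I_{T_0}+\dots+I_{T_i}),$$
the sum being over chains of cuts. The Čech differential makes them a complex $Q$, with an augmentation $\mathcal O_X\to Q$.

Let $\Delta\subset X$ be the divisor of curves having a tail of genus one on which $a$ is the only marked point.

**Lemma 3.1.** *The sheaf $F\otimes Q^i$ is built from direct images, under gluing maps, of exterior products $F'\boxtimes F''$. Here $F'$ is a basic bundle on some $\overline{\mathcal M}_{h,k}$ with $h\ge g-2r$ and $k\le m+1+3r$. It has at most $s$ factors $\mathcal N$, the same exponent at $a$ as $F$, and size smaller than $\|n\|$.*

*The same holds for $F(-\Delta)\otimes Q^i$, with $F'(-\Delta)$ in place of $F'$.*

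*Proof.* A chain defines a stratum whose edges are those of the $\partial T_j$, and $T_0$ is one of its vertices. Filter the summand of this chain by the powers of the ideal of the stratum. The graded pieces are sums of conormal monomials $\prod t_e^{j_e}$ which do not lie in $I_{T_0}$. On the factor of $T_0$ we get exponents $j_e$ at the nodes and the old exponents at the marked points. The size is therefore less than $\tau(T_0)+\sum_{p_i\text{ on }T_0}\sqrt{\nu_i}=\|n\|$.

Since $T_0$ has genus $\ge2$ and every component of its complement carries some $p_i$, the divisor $\Delta$ pulls back to the divisor $\Delta$ of this factor. ∎

**Theorem 3.2.** *A class in $H^q(X,F)$ which vanishes in $H^q(X,F\otimes Q)$ restricts to zero on $X^\circ$.*

The proof takes up the rest of this section.

### 3.2. A family of functions

Apply Lemma 2.2 at a point with $\nu_i>0$. This gives $E\ge\varepsilon\delta$ such that $\sum\nu_i\psi_i-E$ is nef and big. Put
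$$b=4g-1+m,\qquad\eta=1/b,\qquad C=m(2g+2).$$
Choose an integer $L$ so large that
$$L\ge C,\qquad \frac L{L+C}\ge1-\eta^2,\qquad \frac{2g\|n\|}L\le\eta\varepsilon.\tag{3.1}$$
Put $e_i=\lceil L\sqrt{\nu_i}\,\rceil$, $d_i=e_i+2g+1$ and $d=\sum d_i$. Put $\theta_i=\nu_i/e_i$ (zero if $\nu_i=0$) and $\theta=\sum\theta_i$. Note that $\theta_i\le\sqrt{\nu_i}/L$.

The line bundle $\mathcal O(\sum d_ip_i-(d-2g)a)$ has degree $2g$, so its sections define a $\mathbb P^g$-bundle $\mathbb P\to X^\circ$. A point of $\mathbb P$ is a function $f$, given up to a scalar, with
$$\operatorname{div}f=(d-2g)a+Z-\sum d_ip_i,\qquad Z\ge0,\quad\deg Z=2g.$$
We have $\dim\mathbb P=b-1$. The form $df/f$ has at most $b$ zeros, and the critical values of $f$ in $\mathbb C^*$ determine a point of $\mathbb P$ up to finitely many choices. So for generic $f$ the divisor $Z$ is reduced and disjoint from the marked points, and there are $b$ generic critical values $c_1,\dots,c_b\in\mathbb C^*$. Let $\sigma_k$ be their $k$-th elementary symmetric function.

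Choose a smooth projective variety $Y\to X$ whose part $Y^\circ$ over $X^\circ$ maps onto $\mathbb P$ by a proper generically finite map. We normalize $f$ over the function field of $Y$. We require that $Y\to X$ factor through the modification carrying $E$, and that $f$ extend to a family of admissible covers over $Y$ [HM]. We shall replace $Y$ by further alterations when convenient.

For a prime divisor $v$ of $Y$ put $|\cdot|=\exp(-\operatorname{ord}_v)$. The dual graph $\Gamma_v$ of the curve at the generic point of $v$ is a metric graph. Its edges have lengths $\ell_e=\operatorname{ord}_vt_e$, and its total length is $\lambda=\operatorname{ord}_v\delta$. The function $\varphi=\log|f|$ is piecewise linear on $\Gamma_v$. By the *slope formula* [BPR, Thm. 5.15], the sum of its outgoing slopes at a point is the number of zeros minus the number of poles of $f$ retracting to that point. Poles retract to vertices, so $\varphi$ is convex on edges. We write $\varphi_i$ for its value at the vertex carrying $p_i$.

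**Lemma 3.3.** *For every real $y$, the number of $k$ with $\log|c_k|=y$ is at least $\sum_{\varphi(w)=y}\chi(w)$.*

*Proof.* Pass to the stable model in which the points of $Z$ are marked as well. This does not decrease the $\chi(w)$. On it, $df/f$ is a regular section of $\omega_{\log}$. It is a generator at all marked points and at the nodes where $\varphi$ has nonzero slope.

Let $C_y$ be the union of the components on which $\varphi=y$. Then $df/f$ is a generator where $C_y$ meets the other components, so the vertical part of its divisor has degree zero on $C_y$. Hence the number of its zeros specializing to $C_y$ is the degree of $\omega_{\log}$ on $C_y$. At each of these zeros $\log|f|=y$. ∎

### 3.3. A vanishing theorem on $Y$

The coefficients of $f$ at $p_i$ with pole orders $d_i,\dots,e_i+1$ form a rational section of a bundle filtered by $\psi_i^{-d_i},\dots,\psi_i^{-e_i-1}$. After a blow-up this section spans a subbundle $\mathcal O(-A_i)$, and then $A_i-e_i\psi_i$ is nef. As $f$ has at most $2g$ zeros in the residue disc of $p_i$, its Gauss norm is attained on one of these coefficients. So $\operatorname{ord}_vA_i=\varphi_i$ for every $v$.

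For $r\le k\le b$ put
$$D_k=(1+\eta)\Big(\sum_i\theta_iA_i+\frac\theta k\operatorname{div}\sigma_k\Big)-\eta E .$$
These divisors need not be effective. Numerically,
$$D_k-\sum\nu_i\psi_i\equiv(1+\eta)\sum\theta_i(A_i-e_i\psi_i)+\eta\Big(\sum\nu_i\psi_i-E\Big).$$
The first term is nef, and big on the generic fibre over $X$. The second comes from a nef and big class on the modification of $X$. So the sum is nef and big.

After an alteration we may assume three things: the $D_k$ are integral, they are totally ordered near every point, and the preimage of $\delta$ has simple normal crossings. Put $G=\min_kD_k$.

**Lemma 3.4.** *We have $H^q(Y,F(-G))=0$.*

*Proof.* For a nonempty set $J$ of indices put $D_J=\max_{k\in J}D_k$. Near any point of a curve $\gamma\subset Y$ we have $D_J=D_k$ for some $k$. Then $\gamma$ does not lie in the effective divisor $D_J-D_k$, and so $D_J\cdot\gamma\ge D_k\cdot\gamma$. Hence $D_J-\sum\nu_i\psi_i$ is nef and big. By Lemma 2.1, $F(-D_J)$ has no cohomology in degrees $<b-1-s$.

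As the $D_k$ are locally totally ordered, the sheaves $\bigoplus_{|J|=j+1}\mathcal O(-D_J)$, $0\le j\le b-r$, form a left resolution of $\mathcal O(-G)$. So $F(-G)$ has no cohomology in degrees $<r-1-s$. ∎

### 3.4. The size of $G$

We attach to each $v$ a set $c(v)$ of cuts of $\Gamma_v$. Order the numbers $y_k=\log|c_k|$ so that $y_1\ge\dots\ge y_b$. Let $y>y_r+2g\lambda$ be generic. Let $\Omega$ be the component of $\{\varphi<y\}$ which contains the vertex of $a$, or the empty set if there is none.

At most $2g$ zeros of $f$ retract to any other component of $\{\varphi<y\}$. The slope formula, applied to the sublevel sets inside such a component, shows that the slopes of $\varphi$ there are at most $2g$ in absolute value. So every vertex $w\notin\Omega$ has $\varphi(w)\ge y-2g\lambda>y_r$. By Lemma 3.3 these vertices have total $\chi$ less than $r$. In particular $\Omega$ is not empty.

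Let $T_y$ be the set of vertices of $\Omega$. By convexity, the boundary of $\Omega$ has one point on each edge $e\in\partial T_y$ and no other points. The outgoing slope $\mu_e$ at that point is positive. By the slope formula, every component of the complement of $\Omega$ carries a pole, and
$$\sum_{e\in\partial T_y}\mu_e\le\sum_{p_i\text{ not on }T_y}d_i\le L\,\tau(T_y)+C .\tag{3.2}$$
So $T_y$ is a cut whenever $\tau(T_y)>0$. We let $c(v)$ be the set of these cuts.

**Lemma 3.5.** *If a monomial $t^j=\prod t_e^{j_e}$ lies in $I_T$ for all $T\in c(v)$, then $\operatorname{ord}_vt^j\ge\operatorname{ord}_vG$.*

*Proof.* Put $S=\sum_i\theta_i(\varphi_i-y_r)^+$. Let $y$ be as above and $\tau=\tau(T_y)$. If $\tau>0$, then $\tau\ge1$, and the Cauchy–Schwarz inequality together with (3.2) gives
$$\sum_{e\in\partial T_y}\frac{j_e}{\mu_e}\ge\frac{(\sum\sqrt{j_e})^2}{\sum\mu_e}\ge\frac{\tau}{L+C}\ge\frac L{L+C}\sum_{\varphi_i>y}\theta_i .$$
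If $\tau=0$, the last sum is zero. Integrate over $y>y_r+2g\lambda$. The integral of the left side is at most $\sum j_e\ell_e$, so by (3.1)
$$\operatorname{ord}_vt^j\ge\frac L{L+C}\,S-2g\theta\lambda\ge(1-\eta^2)S-\eta\varepsilon\lambda .$$

Now let $k\ge r$ be the largest index with $y_k=y_r$. Then $\log|\sigma_k|=y_1+\dots+y_k$, and so
$$\tfrac1k\log|\sigma_k|\ge y_r+\eta(y_1-y_r).$$
By Lemma 3.3 we have $\varphi_i\le y_1$ for all $i$, whence $\theta(y_1-y_r)\ge S$. It follows that
$$\operatorname{ord}_vD_k=(1+\eta)\Big(\sum\theta_i\varphi_i-\frac\theta k\log|\sigma_k|\Big)-\eta\operatorname{ord}_vE\le(1-\eta^2)S-\eta\varepsilon\lambda.\qquad∎$$

In particular $G\le0$ on $Y^\circ$, where $c(v)$ is empty.

**Lemma 3.6.** *The map $H^q(X^\circ,F)\to H^q(Y^\circ,F(-G))$ is injective.*

*Proof.* Let $H_i\subset\mathbb P$ be the divisor on which the leading coefficient of $f$ at $p_i$ vanishes. It is a hyperplane subbundle, because a line bundle of degree $2g$ has no base points.

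Let $v$ meet $Y^\circ$, and scale $f$ so that $\varphi=0$. A critical value with $|c|>1$ is taken in the residue disc of some $p_i$. Write $f=t^{-d_i}\sum h_jt^j$ there. Then $\max|h_j|=1$, and this is attained at an index $j\le2g<d_i$. The series $\sum h_jt^j$ and $\sum(j-d_i)h_jt^j$ therefore have the same Newton polygon up to that index. So the absolute values of the critical points in the disc have product $|h_0|$.

Since $|f|\le|t|^{-d_i}$ on the disc, we get $\log|\sigma_k|\le\sum d_i\operatorname{ord}_vH_i$ for all $k$. Hence on $Y^\circ$
$$0\le-G\le\frac{(1+\eta)\theta}{r}\sum d_iH_i .$$
The coefficients on the right have sum less than $1$, since $\theta d\le2\|n\|^2\le r/2$. So this divisor is Kawamata log terminal on $\mathbb P$, and therefore $\mathcal O(-G)\subset\omega_{Y^\circ/\mathbb P}$. The trace map now splits the map from $H^q(\mathbb P,F)=H^q(X^\circ,F)$ to $H^q(Y^\circ,F(-G))$. ∎

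*Proof of Theorem 3.2.* Write $\rho:Y\to X$. For a geometric point $z$ of $Y$, let $c(z)$ be the union of the $c(v)$ over the prime divisors $v$ through $z$. We regard its members as cuts of $\Gamma_{\rho(z)}$.

The set $c(z)$ is a chain. Indeed, the target of the admissible cover at $z$ retracts onto the chain of components joining $0$ to $\infty$. This gives a total preorder on the vertices of $\Gamma_{\rho(z)}$, and for each $v$ through $z$ the function $\varphi$ is weakly increasing for it. So every member of $c(z)$ is the component of $a$ in a lower set of one and the same preorder.

The set $c(z)$ can only shrink under generization. Hence the complex of étale sheaves $\rho^{-1}Q$ has a quotient $R$ whose stalk at $z$ retains only the chains contained in $c(z)$. This stalk is the full Čech complex of the monomial ideals $I_T$, $T\in c(z)$. So it resolves $\mathcal O_{\rho(z)}/\bigcap_{T\in c(z)}I_T$. The fibre of $\rho^{-1}\mathcal O_X\to R$ is thus quasi-isomorphic to the ideal with stalks $\bigcap_{T\in c(z)}I_T$. By Lemma 3.5 this ideal maps to $\mathcal O_Y(-G)$.

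Let $K$ be the fibre of $\mathcal O_X\to Q$. We have obtained a map $\rho^{-1}K\to\mathcal O_Y(-G)$ which is the natural one over $X^\circ$. A class as in the theorem lifts to $H^q(X,F\otimes K)$. Its image in $H^q(Y^\circ,F(-G))$ therefore comes from $H^q(Y,F(-G))$, which is zero by Lemma 3.4. Lemma 3.6 completes the proof. ∎

## 4. Negative exponents and the boundary

**Proposition 4.1.** *Let $F$ be a basic bundle on $\overline{\mathcal M}_{g,m}$ and let $q\ge0$. For large $g$:*

- *$(a_q)$ the local cohomology of $F$ along each open boundary stratum vanishes in degrees $\le q$;*
- *$(b_q)$ if $F$ is mixed, then $H^q(\overline{\mathcal M}_{g,m},F)=0$;*
- *$(c_q)$ if $F$ is mixed, then $H^{q-1}(\mathcal M_{g,m},F)=0$.*

*Proof.* We use induction on $q$. We first prove $(c_q)$ and $(a_q)$ together, by induction on the size. Both are trivial for $q=0$.

*Proof of $(c_q)$.* We use a further induction on $m$. Suppose that the exponent at $p_m$ is $-k<0$, and let $\pi$ forget $p_m$. Twisting $\omega_{\log}^{-j}$ by $jp_m$ shows that $\mathcal N_j$ is built from $\pi^*\mathcal N_j$ and negative powers of $\psi_m$. So we may assume that $B$ is a pull-back. Then
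$$F=\pi^*F_0\otimes\omega_{\log}^{-k}\Big(\sum_{i<m}n_iS_i\Big),$$
where the $S_i$ are the sections of $\pi$ and $F_0$ is basic with exponents $n_1,\dots,n_{m-1}$. It follows that $R\pi_*F$ is built from the following objects:

- $F_0\otimes\mathcal N_k[-1]$;
- $F_0\otimes\psi_i^{j}[-1]$, for $0\le j<-n_i$;
- $F_0\otimes\psi_i^{-j}$, for $1\le j\le n_i$.

Those of the last kind have smaller size than $F$. So $H^q_\delta(R\pi_*F)=0$, by $(a_{q-1})$ and by $(a_q)$ for smaller sizes. With $(b_{q-1})$ this gives $H^{q-1}(U,F)=0$, where $U=\pi^{-1}\mathcal M_{g,m-1}$.

Hence $H^{q-1}(\mathcal M_{g,m},F)$ embeds in the local cohomology of $F|_U$ in degree $q$ along the $S_i$. That group vanishes if $H^{q-1}(S_i\cap U,F(lS_i))=0$ for all $l\ge1$. Now $S_i\cap U\cong\mathcal M_{g,m-1}$, and the restriction of $F(lS_i)$ is $F_0$ with $n_i$ replaced by $-l$. This bundle is mixed and of size at most $\|n\|$, so the induction applies.

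*Proof of $(a_q)$.* Consider a stratum with $k\ge1$ edges. Its local cohomology in degree $j$ is computed from $H^{j-k}$ of the stratum, with coefficients in $F$ twisted by a positive power of the normal line of every edge. We may therefore assume $k\le q$. Then some vertex has genus at least $(g-q)/(q+1)$, and it has at most $m+2q$ special points. On this vertex the coefficients are built from mixed basic bundles of size at most $\|n\|$. We conclude by $(c_j)$ for $j\le q$ and the Künneth formula.

*Proof of $(b_q)$.* We use induction on the size. If the size is zero, then $\psi^{-n}$ is nef and big, and we apply Lemma 2.1 on an alteration. Otherwise let $a$ be a point with negative exponent, and choose $r$ as in Section 3, independently of $g$. The bundles $F'$ of Lemma 3.1 are mixed and of smaller size. So $H^q(F\otimes Q)=0$ for large $g$. By Theorem 3.2, $H^q(\overline{\mathcal M}_{g,m},F)$ restricts to zero on $\mathcal M_{g,m}$. This restriction is injective by $(a_q)$. ∎

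Consequently, in a fixed degree and for large $g$, a basic bundle has the same cohomology on every nonempty open union of strata of $\overline{\mathcal M}_{g,m}$.

## 5. Stability and plane curves

### 5.1. Degenerate coordinates

Consider the power series
$$t=u(z+u_1z^2+u_2z^3+\cdots),$$
where $u$ is allowed to vanish. (The same device appears in the cone of principal parts of [ELSV].) The group $\mathbb G$ acts on these by substitution in $t$. Rescaling $z$ commutes with this action and gives $u$ weight $1$ and $u_k$ weight $k$.

Let $W_n$ be the weight $n$ part of $\mathbb C[u,u_1,u_2,\dots]$. It contains $\mathbb Cu^n\cong\mathbb C_n$, and the quotient is built from the $\mathbb C_k$ with $0\le k<n$.

We claim that $H^\bullet(\mathbb G,W_n)=0$ for $n>0$. The weight $n$ part of $\mathbb C[u^{\pm1},u_1,\dots]$ is a summand of the regular representation and has no invariants, so it has no cohomology. Its quotient by $W_n$ is built from the $\mathbb C_k$ with $k<0$, and these have no cohomology either.

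For $n\in\mathbb N^m$ let $\mathcal A_n$ be the bundle associated with $W_{n_1}\boxtimes\dots\boxtimes W_{n_m}$. It contains $\psi^n$, and the quotient is built from bundles $\psi^{n'}$ with $n'\in\mathbb N^m$ of smaller size.

**Proposition 5.1.** *If $n\in\mathbb N^m$ is nonzero, then $H^q(\overline{\mathcal M}_{g,m},\mathcal A_n)=0$ for large $g$.*

For $n=0$ we have $\mathcal A_0=\mathcal O$, and
$$H^q(\overline{\mathcal M}_{g,m},\mathcal O)=0\quad\text{for $q>0$ and large $g$.}\tag{5.1}$$
Indeed, the conjugate space of holomorphic $q$-forms embeds in $H^q(\mathcal M_{g,m};\mathbb C)$ with Hodge type $(q,0)$ [De]. That group is stably spanned by polynomials in the kappa and psi classes [Ha, MW, L2].

*Proof that Proposition 5.1 implies Theorem 1.1.* The second map of the theorem is an isomorphism by Proposition 4.1. The first is an isomorphism for $V=W_{n_1}\boxtimes\dots\boxtimes W_{n_m}$, by Proposition 5.1 and (5.1). By induction on the size and the five lemma, it is then an isomorphism for the characters with $n\in\mathbb N^m$. For the other characters both sides vanish, by Proposition 4.1. Every $V$ is an iterated extension of characters. ∎

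We prove Proposition 5.1 by induction on the size. **From now on we fix $n\neq0$ and assume the proposition for all smaller sizes, in all degrees and for any number of points.** Points of exponent zero are allowed.

### 5.2. Adding a handle

Let $a$ be an extra point of exponent zero. The divisor $\Delta$ is $\overline{\mathcal M}_{g-1,m+1}\times\overline{\mathcal M}_{1,2}$. The stacks $\overline{\mathcal M}_{1,2}$ and $\overline{\mathcal M}_{1,3}$ have rational coarse spaces, so their structure sheaves have no higher cohomology. Restriction to $\Delta$ therefore defines a map
$$\operatorname{st}:H^q(\overline{\mathcal M}_{g,m+1},\mathcal A_n)\to H^q(\overline{\mathcal M}_{g-1,m+1},\mathcal A_n).$$

**Lemma 5.2.** *The map $\operatorname{st}$ is injective for large $g$.*

*Proof.* Let $n'\ge0$ have smaller size than $n$. By the induction hypothesis and (5.1), restriction to $\Delta$ is stably an isomorphism for $\mathcal A_{n'}$. So $\mathcal A_{n'}(-\Delta)$ has stably no cohomology, and by induction on the size neither has $\psi^{n'}(-\Delta)$.

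A class $x$ in the kernel of $\operatorname{st}$ comes from $H^q(\mathcal A_n(-\Delta))$. By what we just saw, it then comes from $H^q(\psi^n(-\Delta))$. Let $x_1\in H^q(\psi^n)$ be the image of such a lift. Lemma 3.1 shows that $H^q(\psi^n(-\Delta)\otimes Q)=0$, so $x_1$ vanishes in $H^q(\psi^n\otimes Q)$. By Theorem 3.2 and Proposition 4.1 we have $x_1=0$, and hence $x=0$. ∎

### 5.3. Plane curves

Put $N=\sum n_i$. Let $\mathcal C_{g,m}\to\overline{\mathcal M}_{g,m}$ be the bundle of degenerate coordinates at the $m$ points, truncated after $u_N$. Then $H^q(\overline{\mathcal M}_{g,m},\mathcal A_n)$ is a summand of the weight $N$ part of $H^q(\mathcal C_{g,m},\mathcal O)$.

If there are further marked points without coordinates, then gluing two of them or forgetting one induces a map of these bundles. (When a forgotten point approaches $p_i$, the function $u$ gets multiplied by the node parameter.) So both operations define pull-backs on the cohomology of $\mathcal A_n$.

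**Lemma 5.3.** *For every $h\ge2$ there is a $g>h$ with the following property. Suppose that $\xi\in H^q(\overline{\mathcal M}_{g,m},\mathcal A_n)$ and $\xi'\in H^q(\overline{\mathcal M}_{h,m},\mathcal A_n)$ have the same pull-back to $\overline{\mathcal M}_{h,m+2(g-h)}$, under gluing and forgetting respectively. Then $\xi'$ vanishes on $\mathcal M_{h,m}$.*

*Proof.* Only structure sheaves occur in this proof, so we may pass to coarse spaces. Fix coprime integers $d,d'\ge2h+N+5$, and constants $\gamma_1,\dots,\gamma_m\in\mathbb C^*$ with distinct $d$-th powers. Let $\mathbb A$ be the affine space of polynomials
$$\prod_{i=1}^m(y^d-\gamma_i^dx^{d'})+\sum_{d\alpha+d'\beta<mdd'-N}f_{\alpha\beta}\,x^\alpha y^\beta .$$
They define curves of a fixed arithmetic genus $g$ in the weighted projective plane $\mathbb P(1,d,d')$, and the general one is smooth. Each has $m$ smooth points at infinity. At the $i$-th of these there is a unique coordinate $z_i$ with $x=z_i^{-d}$ and $y=\gamma_iz_i^{-d'}+\cdots$. This defines a rational map $\mathbb A\dashrightarrow\mathcal C_{g,m}$, which is regular on the locus of stable curves. It is equivariant if $f_{\alpha\beta}$ is given the weight $mdd'-d\alpha-d'\beta>N$.

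*The class $\xi$ vanishes on this family.* We first check that the closure of the graph is proper over $\mathbb A$. Take a generically smooth member over a discrete valuation ring. The set $|z_i|<1$ is an open disc containing no marked point but $p_i$. It therefore lies in the residue disc of $p_i$ on the stable model. If $t$ is a coordinate on that residue disc, then $t(z_i)$ is an injective map of the open unit disc into itself. So $|u|\le1$ and $|u_k|\le1$, as required.

Let $\tilde{\mathbb A}$ be a resolution of the closure of the graph which is an isomorphism over the locus of stable curves. Then $H^q(\tilde{\mathbb A},\mathcal O)=H^q(\mathbb A,\mathcal O)$. This is zero for $q>0$, and for $q=0$ it has no part of weight $N$. So $\xi$ vanishes on $\tilde{\mathbb A}$.

*Curves of genus $h$ occur in this family.* Let $\mathcal C^\circ$ be the part of $\mathcal C_{h,m}$ over $\mathcal M_{h,m}$. Locally on $\mathcal M_{h,m}$ choose a coordinate $t$ at $p_i$. For $d-N\le k\le d$ choose a function $g_k$ with its only pole at $p_i$ and with $g_k=t^{-k}+O(t^{-(d-N-1)})$. Expand $z^{-d}=\sum_k\beta_k(u/t)^k$; here $\beta_k$ is a polynomial of weight $d-k$ in the $u_j$. Consider the functions
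$$x_i=\sum_{k=d-N}^d\beta_ku^kg_k+u^{d-N-1}\zeta,\qquad\zeta\in H^0\big(\mathcal O((d-N-1)p_i)\big).$$
A change of the local choices translates $\zeta$ by a regular section. So the $\zeta$ form an affine bundle over $\mathcal C^\circ$, whose fibre coordinates have weight $N+1$.

Define $y_i$ in the same way with $d'$. Let $\mathbb V\to\mathcal C^\circ$ be the fibre product of these $2m$ affine bundles. The fibre coordinates do not contribute to weight $N$, so $H^q(\mathcal M_{h,m},\mathcal A_n)$ embeds in $H^q(\mathbb V,\mathcal O)$.

Put $x=\sum x_i$ and $y=\sum\gamma_iy_i$. At $p_i$ we have
$$x=z^{-d}(1+O(z^{N+1})),\qquad y=\gamma_iz^{-d'}(1+O(z^{N+1})),$$
and all coefficients of these expansions are regular on $\mathbb V$. The characteristic polynomial of $y$ over $\mathbb C[x]$ is the product of its Puiseux factors at infinity. It therefore defines a morphism $\mathbb V\to\mathbb A$, which is compatible with the truncated coordinates.

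Where all the $u$ are nonzero, $x$ and $y$ vary in translates of complete linear systems of degree at least $2h+4$. So for a general point of $\mathbb V$, the map $(x,y)$ is birational onto a curve whose only singularities are $g-h$ nodes.

*Conclusion.* Gluing is a finite map. So the fibre product
$$\mathbb V\times_{\mathbb A}\tilde{\mathbb A}\times_{\mathcal C_{g,m}}\mathcal C_{h,m+2(g-h)}$$
is proper over $\mathbb V$, where the last $2(g-h)$ points carry no coordinates. Labelling the branches of the nodes of the general curve gives a component $\tilde{\mathbb V}$ which maps onto $\mathbb V$. Its two maps to $\mathcal C_{h,m}$ agree generically, hence everywhere. So the pull-back of $\xi'$ to $\tilde{\mathbb V}$ equals that of $\xi$, which is zero. As $H^q(\mathbb V,\mathcal O)\to H^q(\tilde{\mathbb V},\mathcal O)$ is injective, the lemma follows. ∎

### 5.4. Points of exponent zero

To apply Lemma 5.3 we need classes which do not depend on the position of the nodes. We obtain them by regarding cohomology as a polynomial functor of the set of points of exponent zero. (Such functors are used for holomorphic forms in [CLPW].)

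Let $I$ be the set of points with positive exponent. Let $\mathcal W$ be the direct image of the structure sheaf of the universal smooth curve with the points of $I$ removed. For $J\supset I$, a further set $Z$ of points of exponent zero, and large $g$, we have
$$H^q(\overline{\mathcal M}_{g,J\sqcup Z},\mathcal A_n)=H^q(\mathcal M_{g,J},\mathcal A_n\otimes\mathcal W^{\otimes Z}).\tag{5.2}$$
Indeed, the fibre power of the punctured curve is smooth and affine over $\mathcal M_{g,J}$. Its preimage in $\overline{\mathcal M}_{g,J\sqcup Z}$ is proper and birational over it, and is an open union of strata. So Proposition 4.1 applies.

Take $J=I\cup\{a\}$ and denote the group (5.2) by $H_g(Z)$. For $z\in Z$, restriction to the divisor where $z$ and $a$ collide gives a map $r_z:H_g(Z)\to H_g(Z\smallsetminus\{z\})$. Put $R_g(Z)=\bigcap_z\ker r_z$. We have $\mathcal W=\mathcal O\oplus\mathcal W_a$, where $\mathcal W_a$ consists of the functions vanishing at $a$. So for large $g$,
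$$H_g(Z)=\bigoplus_{Z'\subset Z}R_g(Z'),\qquad R_g(Z)=H^q(\mathcal M_{g,J},\mathcal A_n\otimes\mathcal W_a^{\otimes Z}),\tag{5.3}$$
the summands being embedded by pull-back. The maps $\operatorname{st}$ and $r_z$ commute, as both composites are restriction to a stratum with a factor $\overline{\mathcal M}_{1,3}$.

**Lemma 5.4.** *For every $Z$ we have $R_g(Z)=0$ for large $g$.*

*Proof.* Suppose first that $|Z|>q+N$. Taking principal parts gives an exact sequence
$$0\to\mathcal W_a\to\mathcal T\to\mathcal N_0\to0,$$
in which $\mathcal T$ is built from the $\psi_i^{-j}$ with $i\in I$ and $j\ge1$. So it suffices that $\mathcal A_n\otimes\mathcal T^{\otimes(|Z|-k)}\otimes\mathcal N_0^{\otimes k}$ have no cohomology in degree $q-k$, for $0\le k\le q$. As $|Z|-k>N$, this sheaf is built from mixed basic bundles, and Proposition 4.1 applies.

We continue by descending induction on $|Z|$. Choose $h$ so large that the following hold in every genus $\ge h$:

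- $\operatorname{st}$ is injective on the groups indexed by $Z$;
- (5.3) holds for $Z$ with up to two points added;
- the groups $R$ vanish for $Z$ with one or two points added;
- restriction to the smooth curves is injective on the groups indexed by $Z$.

Let $g$ be given by Lemma 5.3, applied to the set of all points $J\sqcup Z$. Let $\xi_g\in R_g(Z)$ and put $\xi_{k-1}=\operatorname{st}\xi_k\in R_{k-1}(Z)$ for $h<k\le g$.

Pull $\xi_k$ back to $H_{k-1}(Z\sqcup\{z',z''\})$ by gluing $z'$ to $z''$. The result is killed by $r_z$ for all $z\in Z$. So in (5.3) it only has components indexed by sets containing $Z$. By the choice of $h$, it is then pulled back from $R_{k-1}(Z)$. The class from which it is pulled back is found by applying $r_{z'}r_{z''}$. This amounts to attaching a degenerate tail of genus one at $a$, so that class is $\xi_{k-1}$.

By iteration, $\xi_g$ and $\xi_h$ satisfy the hypothesis of Lemma 5.3. Hence $\xi_h=0$, and so $\xi_g=0$ by the injectivity of $\operatorname{st}$. Thus $R_g(Z)=0$. The same injectivity gives the vanishing in every larger genus. ∎

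*Proof of Proposition 5.1.* Lemma 5.4 and (5.3) prove the proposition whenever at least one marked point has exponent zero. By (5.2) with $J=I$, this says that $\mathcal A_n\otimes\mathcal W^{\otimes j}$ has stably no cohomology on $\mathcal M_{g,I}$ for every $j\ge1$. The punctured curve is affine and faithfully flat over $\mathcal M_{g,I}$, so the Amitsur complex
$$0\to\mathcal O\to\mathcal W\to\mathcal W^{\otimes2}\to\cdots$$
is exact. Hence $\mathcal A_n$ has stably no cohomology on $\mathcal M_{g,I}$. By Proposition 4.1 it has none on $\overline{\mathcal M}_{g,I}$ either. ∎

This completes the proof of Theorem 1.1.

**Remark 5.5.** Let $\hat{\mathcal M}_{g,m}$ be the moduli space of smooth curves with formal coordinates at $m$ points, on which the Virasoro algebra acts. Its structure sheaf is graded by $\mathbb Z^m$. The weight $n$ part differs from $\mathcal A_n$ (or from zero, if $n\notin\mathbb N^m$) by a sheaf built from mixed bundles. So in each fixed degree and weight, and for large $g$, the cohomology $H^\bullet(\hat{\mathcal M}_{g,m},\mathcal O)$ is that of a point.

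## 6. Bidifferentials, projective structures and differential forms

*Proof of Corollary 1.2.* All statements below are meant in fixed degrees and for large $g$.

(1) For $k\ge2$ we have $H^q(\mathcal M_g,\pi_*\omega^k)=H^q(\mathcal M_{g,1},\psi^k)$, so Theorem 1.1 and Goncharova's theorem apply. For $k=1$, the cohomology of $\psi$ is a line in degree $1$, and that of $R^1\pi_*\omega=\mathcal O$ is a line in degree $0$. The trace maps the first onto the second, since the relative Chern class of $\omega$ has trace $2g-2$. So $\mathbb E$ has no cohomology.

(2) The group $H^1(\mathbb G,\mathbb C_2)$ is spanned by the Schwarzian derivative, which is the transition cocycle for projective structures. This gives the assertion for $\mathcal P$.

For $\mathcal B$, consider the bundle $\omega\boxtimes\omega$ of bidifferentials on the fibre square of the universal curve, with the involution which exchanges the factors. Since $\mathbb E$ has no cohomology, the invariant part of the cohomology of $\omega\boxtimes\omega$ is $H^\bullet(\mathcal M_g,\operatorname{Sym}^2\mathbb E)$.

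Off the diagonal, Theorem 1.1 gives the line $H^1(\mathbb G,\mathbb C_1)^{\otimes2}$, on which the involution acts as $-1$. The polar parts of order $j\ge1$ along the diagonal form the bundle $\psi^{2-j}$, on which it acts as $(-1)^j$. So the only invariant contribution is $H^0(\mathcal O)$, for $j=2$; this is the biresidue. Its image under the connecting map is the class of $\mathcal B$. This class is therefore nonzero and spans $H^\bullet(\mathcal M_g,\operatorname{Sym}^2\mathbb E)$.

(3) The sections of $\bigotimes_{i=1}^m\pi_*\omega^{k_i}$ embed in $H^0(\mathcal M_{g,m},\psi^{(k_1,\dots,k_m)})$, which is zero.

(4) By [De], $H^q(\overline{\mathcal M}_g,\Omega^p(\log\delta))=\operatorname{gr}_F^pH^{p+q}(\mathcal M_g;\mathbb C)$, and by [Ha, MW] this has the stated value. So it suffices to prove statement $(a)$ of Proposition 4.1 for $\Omega^p(\log\delta)$.

On an open stratum, $\Omega^1(\log\delta)$ is built from trivial bundles and the cotangent bundles of the vertices. As in the proof of $(a)$, we are reduced to showing that $\psi^n\otimes(\Omega^1)^{\otimes j}$ has stably no cohomology on $\mathcal M_{h,k}$. Here $k\ge1$, $j\le p$, and all $n_i$ are negative.

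The bundle $\Omega^1=\pi_*\omega^2(\sum p_i)$ is the kernel of a surjection from $\pi_*\omega^2(*\sum p_i)$ onto a sheaf built from the $\psi_i^{-l}$, $l\ge0$. The tensor powers of $\pi_*\omega^2(*\sum p_i)$ are direct images from fibre powers of the punctured curve. Stratify these fibre powers by their diagonals. The local cohomology along each stratum is built from line bundles $\psi^{n'}$ on some $\mathcal M_{h,k+k'}$, with $k'\le p$. Their exponents are negative at the original points and at most $2p$ at the others. These bundles are mixed, and Proposition 4.1 applies. ∎

Combined with [L3], part (2) says that for large $g$ the Lagrangian supplements of the Hodge bundle form, up to rescaling, the only nontrivial torsor under $\operatorname{Sym}^2\mathbb E$ on $\mathcal M_g$. Likewise the Virasoro cocycle accounts for the only nontrivial torsor under the cotangent bundle.

**Question 6.1.** Does Theorem 1.1 hold for $\psi^n$ in a range which is linear in $q$ and $\|n\|^2$? Pandharipande's descendent bounds for effective divisors [Pa] suggest that this may be so for $q=0$.
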